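\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\co}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ug}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fx}{\mathfrak x}
\newcommand{\EE}{\mathrm E}
\newcommand{\oR}{\overline R}
\newcommand{\oM}{\overline{\mathcal M}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
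\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{On the wall-crossing of patched locally $\Q_p$-analytic representations of $\GL_n(K)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\pi(D)$ be the locally $\Q_p$-analytic representation of $\GL_n(K)$ attached by patching to a Galois representation $\rho$ with integral Sen weights. Ding conjectured that $\pi(D)$ is a quotient of its wall-crossing. We prove this for every $n$ and every $p$-adic field $K$ when $\Hom(\rho,\rho(1))=0$, and we show by an example that this condition cannot be dropped. For $n=2$, every $K$ and generic $\rho$, we prove his conjectures on the exactness, the dimensions and the duality of the Hodge filtration hypercubes, and we show that the wall-crossing multiplies the locally algebraic vectors by $2^{[K:\Q_p]}$.
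\end{abstract}

\tableofcontents

\section{Introduction}

Fix a $p$-adic field $K$ of degree $d_K$ and an integer $n\geq 2$ with $p\nmid 2n$. Let $E$ be a large coefficient field and $\Sigma_K:=\{\sigma:K\hookrightarrow E\}$. The patching construction of \cite{CEG1} attaches to $\rho:\Gal_K\ra\GL_n(E)$, and to some auxiliary data, an admissible unitary Banach representation of $\GL_n(K)$. We write $D:=D_{\rm rig}(\rho)$, and $\pi(D)$ for the locally $\Q_p$-analytic vectors of this Banach representation. We assume that the Sen weights $\mathbf h=(h_{1,\sigma}\geq\dots\geq h_{n,\sigma})_\sigma$ of $\rho$ are integers. Put $\theta_K:=(n-1,\dots,0)_\sigma$ and $\lambda:=\mathbf h-\theta_K$. Then $\pi(D)$ has infinitesimal character $\chi_\lambda$ by \cite{DPS1}.

In \cite{Di}, Ding studies $\pi(D)$ through its translation $\pi(\Delta):=T_\lambda^{-\theta_K}\pi(D)$ to the most singular weight, and through the wall-crossing $\Theta\pi(D):=T_{-\theta_K}^\lambda\pi(\Delta)$. Let $\pi(\Delta,\lambda)$ be the largest quotient of $\Theta\pi(D)$ with infinitesimal character $\chi_\lambda$, and $\pi_0(\Delta,\lambda)$ the image of the adjunction map $\pi(D)\ra\Theta\pi(D)$. The two adjunctions give maps
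\[
\pi(\Delta,\lambda)\xrightarrow{\ \kappa_D\ }\pi(D)\xrightarrow{\ \iota_D\ }\pi_0(\Delta,\lambda).
\]
The outer terms are expected to forget the Hodge filtrations of $D$, which should then be encoded in the two maps.

\begin{conjecture}[{\cite[Conj.~1.5 (2), (3)]{Di}}]\label{conj}
(1) The map $\kappa_D$ is surjective.

(2) For strictly dominant $\mathbf h$, the following conditions are equivalent:

(i) $\dim_ED_{\rm dR}(\rho)_\sigma=1$ for all $\sigma\in\Sigma_K$;

(ii) $\kappa_D$ is an isomorphism;

(iii) $\iota_D$ is an isomorphism.
\end{conjecture}

Ding treats $\GL_2(\Q_p)$ using $(\varphi,\Gamma)$-modules. For $\GL_2(\Q_{p^2})$ he proves (1) and (i) $\Rightarrow$ (iii) $\Rightarrow$ (ii), under hypotheses on $\overline\rho$ which make its deformation ring regular (\cite[Thm.~1.6, 4.31, 4.33]{Di}).\footnote{The labels (ii) and (iii) are interchanged between \S~1 and \S~4.1 of \cite{Di}. We follow \S~1.} These hypotheses imply $\Hom_{\Gal_K}(\rho,\rho(1))=0$. This last condition also holds for every irreducible $\rho$.

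Put $d:=d_K\,n(n-1)/2$. We call $D$ \emph{generic} if $\Hom_{(\varphi,\Gamma)}(D[\frac1t],D(1)[\frac1t])=0$. This implies $\Hom_{\Gal_K}(\rho,\rho(1))=0$, and it holds for the generic trianguline modules of \cite{Di}. The zero module is counted as Cohen-Macaulay of every dimension.

\begin{theorem}\label{A}
Let $n$ and $K$ be arbitrary.

(1) Suppose $\Hom_{\Gal_K}(\rho,\rho(1))=0$. Then $\pi(D)^*$ is Cohen-Macaulay of dimension $d$, and $\kappa_D$ is surjective. If $\mathbf h$ is strictly dominant, then (i) $\Rightarrow$ (iii) $\Rightarrow$ (ii).

(2) If $D$ is generic and $\mathbf h$ is strictly dominant, then (ii) $\Leftrightarrow$ (iii).

(3) The hypothesis in (1) cannot be dropped. If $p\geq5$, $K=\Q_p$, and $0\ra E\ra\rho\ra E(1)\ra0$ is non-split, then (i) holds but $\kappa_D$ is not surjective.
\end{theorem}

Suppose now $n=2$. Each $\sigma\in\Sigma_K$ has its own wall-crossing functor $\Theta_\sigma$, with maps ${\rm id}\xrightarrow{\iota_\sigma}\Theta_\sigma\xrightarrow{\kappa_\sigma}{\rm id}$ whose composite is zero. Put
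\begin{equation}\label{functors}
\vartheta^+_\sigma:=\Ker\kappa_\sigma,\qquad\vartheta^-_\sigma:=\Ima\kappa_\sigma,\qquad\nabla^+_\sigma:=\Ker\kappa_\sigma/\Ima\iota_\sigma,\qquad\nabla^-_\sigma:=\Coker\kappa_\sigma,
\end{equation}
and let $\vartheta_I^\pm$, $\nabla_I^\pm$ be the composites over $\sigma\in I$. The modules $\nabla_I^\pm\vartheta_J^\pm\pi(D)^*$, for disjoint $I,J\subset\Sigma_K$, form the two Hodge filtration hypercubes of \cite[\S~4.2]{Di}. Let $\delta_D$ be the central character of $\pi(D)$, and $\EE^i$ the $i$-th Schneider-Teitelbaum dual.

\begin{theorem}[Hodge filtration hypercubes]\label{B}
Let $n=2$ and $K$ be arbitrary. Suppose $D$ is generic and $\mathbf h$ is strictly dominant. Let $I,J\subset\Sigma_K$ be disjoint.

(1) Conjectures 4.19 (1) and 4.24 of \cite{Di} hold. That is, the functors for distinct embeddings commute on $\pi(D)^*$, the sequences in both hypercubes are short exact, $\nabla_I^\pm\vartheta_J^\pm\pi(D)^*$ is Cohen-Macaulay of dimension $d_K-\#I$, and
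\[
\EE^{3d_K+\#I}\big(\nabla_I^\pm\vartheta_J^\pm\pi(D)^*\big)\cong\nabla_I^\mp\vartheta_J^\mp\pi(D)^*\otimes_E\delta_D\circ\det.
\]

(2) $\nabla_I^-\vartheta_I^+\pi(D)^*\cong(\nabla_I^-\pi(D)^*)^{\oplus2^{\#I}}$. In particular, $\pi(\Delta,\lambda)^{\rm lalg}\cong(\pi(D)^{\rm lalg})^{\oplus2^{d_K}}$.

(3) Let $X=\nabla_I^\pm\vartheta_J^\pm\pi(D)^*$ and $\sigma\notin I\cup J$. Then $\nabla_\sigma^+X\cong\nabla^-_\sigma X$, and
\[
\Hom_{\GL_2(K)}(\vartheta_\sigma^+X,\nabla_\sigma^+X)\cong\End_{\GL_2(K)}(\nabla_\sigma^-X)^{\oplus2}\cong\Ext^1_{\GL_2(K)}(\nabla_\sigma^-X,\vartheta_\sigma^-X).
\]
\end{theorem}

Part (1) was known for $d_K=2$ under two purity hypotheses (\cite[Thm.~4.41]{Di}). Parts (2) and (3) extend results of \cite[Thm.~1.8, \S~4.2.4]{Di}, which concern crystabelline $D$ for $d_K=2$ and assume a description of the locally $\sigma$-analytic vectors. For locally $\sigma$-analytic representations in the cohomology of Drinfeld curves and of unitary Shimura curves, $\Ext^1$-groups as in (3) were computed geometrically in \cite{Su} and \cite{QS}. Theorem \ref{cube} gives a version for all $n$.

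Both theorems rest on the following local result. We write $\ug=\bigoplus_\sigma\ug_\sigma$ for $\mathfrak{gl}_n(K)\otimes_{\Q_p}E$.

\begin{theorem}\label{C}
Let $\Pi$ be an admissible Banach representation of $\GL_n(K)$ such that the centre of ${\rm U}(\ug)$ acts on $\Pi^{\rm an}$ through a finite dimensional quotient. Let $Q$ be a coadmissible subquotient of $(\Pi^{\rm an})^*$, and $I\subset\Sigma_K$. Suppose that for each $\sigma\in I$ the associated variety of $\Ann_{{\rm U}(\ug_\sigma)}Q$ contains no regular nilpotent element. Then $\dim Q\leq d-\#I$.
\end{theorem}

The bound for $I=\emptyset$ was asked for in \cite{DPS2}, and was proved by Sorgdrager \cite{Sor} for $n=2$, $p>2$. What matters here is the gain of $\#I$. The argument of \cite{Di} has it only for $n=2$ and $\#I\geq d_K-1$, by means of \cite{DPS2}, and this is why it stops at $d_K=2$. From \cite{Sor} we take the idea of computing symbols of elements of ${\rm U}(\ug)$ for Iwahori-weighted norms of large radius; see also \cite{PDi}. It leads to a variety of nilpotent polynomial matrices, whose dimension we bound by a variant of Laumon's count for the global nilpotent cone \cite{La}.

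The rest of the proof runs as follows. A characteristic zero form of the miracle flatness of \cite{GN} shows that $\pi(D)^*$ is pure of dimension $d$. Theorem \ref{C} then forces $\kappa_D$ to be surjective. For the other statements we work in families. We show that the cokernel of the wall-crossing along a simple root is killed by the corresponding entry of Fontaine's operator. This refines the density argument of \cite[Prop.~4.15]{Di}, and lets us apply miracle flatness again on the locus where this entry vanishes.

We do not prove (iii) $\Rightarrow$ (i). For $\GL_2(\Q_p)$ it says that a de Rham $\rho$ has locally algebraic vectors, so it is a statement of Fontaine-Mazur type. Nor do we address \cite[Conj.~1.5 (1)]{Di}, that $\pi(\Delta,\lambda)$ and $\pi_0(\Delta,\lambda)$ depend only on $D[\frac1t]$ and $\lambda$.

\subsection*{Notation}

Let $\varpi$ be a uniformizer of $K$, $e$ the ramification index, and $K_0$ the maximal unramified subfield. The valuation $v$ is normalized by $v(p)=1$. Let $\cZ$ be the centre of ${\rm U}(\ug)$, and $L(\mu)$ the algebraic representation of highest weight $\mu$.

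Let $\mathfrak A\subset M_n(\co_K)$ be the order of matrices that are upper triangular modulo $\varpi$, and $\mathfrak J$ its radical. Put $H:=1+p^2\mathfrak J$, a uniform group, and let $\cD(H)$ be its distribution algebra over $E$.

For a module $Q$ over a ring $B$, put $\EE^i_B(Q):=\Ext^i_B(Q,B)$. The grade $j_B(Q)$ is the least $i$ with $\EE_B^i(Q)\neq0$. The module is Cohen-Macaulay of grade $j$ if $\EE_B^i(Q)=0$ for $i\neq j$. Over an Auslander regular ring, and for coadmissible modules, it is then pure: all its non-zero submodules have grade $j$. For a coadmissible $\cD(H)$-module, $\dim Q:=n^2d_K-j_{\cD(H)}(Q)$. The grade can be computed at any large enough level of a Fr\'echet-Stein presentation (\cite[\S~8]{ST}). We put $c:=n^2d_K-d$.

\section{A dimension bound}

In this section we prove Theorem \ref{C}. The prime $p$ may be arbitrary here.

\subsection{Nilpotent polynomial matrices}\label{S21}

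Let $k$ be an algebraically closed field. Consider the affine space of matrices $Z(t)\in M_n(k[t])$ of degree $\leq e$ such that $Z(0)$ is upper triangular and the coefficient of $t^e$ is strictly lower triangular.

\begin{proposition}\label{nilp}
Let $f\in k[t]$ have degree $i\leq e$, with $f(0)\neq0$. The closed subset where $Z^n=0$ and $f$ divides $Z^{n-1}$ has dimension at most $en(n-1)/2-i$.
\end{proposition}

\begin{proof}
Let $F$ be the function field of an irreducible component, and $Z\in M_n(F[t])$ its generic point. The dimension of the component is $\dim_F{\rm Der}_k(F)$. Extend each derivation $\partial$ by $\partial t=0$. As the coefficients of $Z$ generate $F$, the $F$-linear map $\partial\mapsto\partial Z$ is injective. We will show that it lands in the sections of a sheaf on $\mathbb P^1_F$ whose cohomology can be computed.

Let $\cA\subset M_n(\co_{\mathbb P^1})$ be the sheaf of matrices that are upper triangular at $0$ and lower triangular at $\infty$. Let $\cJ\subset\cA$ be the ideal of those that are strictly triangular at both points. The sheaf $\cA$ is a sum of copies of $\co$ and $\co(-1)$, so $H^1(\cA)=0$. The trace gives a perfect pairing $\cA\times\cJ\ra\co(-0-\infty)\cong\Omega^1$. Since $Z(0)$ is nilpotent, $Z$ is a global section of $\cJ(e\infty)$.

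Let $\fp\subset M_n(F(t))$ be the stabilizer of the flag $(\Ker Z^j)_j$, and $\fn\ni Z$ its nilradical. The centralizer of $Z$ lies in $\fp$ and has the dimension of $\fp/\fn$. Hence $[\fp,Z]=\fn$, and $[Y,Z]\in\fn$ implies $Y\in\fp$. Put $\cP:=\cA\cap\fp$.

We define a subsheaf $\cN\subset(\cJ\cap\fn)(e\infty)$ of finite colength $i'$. If $Z$ is not regular, take the whole sheaf, so $i'=0$. Suppose $Z$ is regular, and let $a$ be a root of $f$ of multiplicity $i_a$. The flag extends to a full flag of subbundles. Near $a$, a section of $\fn$ induces $n-1$ maps between consecutive graded pieces. For $Z$, their orders of vanishing at $a$ add up to that of $Z^{n-1}$. So we can write $i_a=\sum_ji_{a,j}$ with $i_{a,j}\geq0$, such that the $j$-th map of $Z$ vanishes to order $\geq i_{a,j}$. Let $\cN$ be cut out by these vanishing conditions; then $i'=i$. In both cases $Z$ is a section of $\cN$ and $[\cP,Z]\subset\cN$.

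Put $\cS:=[\cA,Z]+\cN$. By the above, $\cS/\cN\cong\cA/\cP$. The map $\cA\ra\cS$, $Y\mapsto[Y,Z]$, has torsion cokernel, so $H^1(\cS)=0$. The Serre dual of $\cA/\cP$ is $\cJ\cap\fn$. Therefore
\[
h^0(\cS)=\chi(\cN)+\chi(\cA/\cP)=\chi(\cN)-\chi(\cJ\cap\fn)=e\dim\fn-i'.
\]
This is at most $en(n-1)/2-i$. Indeed, in the non-regular case $\dim\fn\leq n(n-1)/2-1$ and $i\leq e$.

It remains to see that $\partial Z\in\cS_y$ for each closed point $y$. There is $g\in\cA_y^\times$ such that $g^{-1}$ carries our flag to a flag of coordinate subspaces; at $0$ and $\infty$ this uses the Bruhat decomposition over the residue field. Put $Z_0:=g^{-1}Zg$. Then
\[
\partial Z=[(\partial g)g^{-1},Z]+g(\partial Z_0)g^{-1}.
\]
The derivation $\partial$ preserves $\cA_y$. It also preserves $g^{-1}\cN_yg$, which is defined by the vanishing of some entries and by bounds on the orders of the others, these bounds being non-zero only when $y\in\mathbb P^1(k)$. So both terms lie in $\cS_y$.
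\end{proof}

\subsection{Characteristic varieties}

Put $w(X):=m/(ne)$ for $X\in\mathfrak J^m\setminus\mathfrak J^{m+1}$. Let $(\zeta_a)$ be a $\Z_p$-basis of $\co_{K_0}$. The elements
\begin{equation}\label{basis}
\zeta_a\varpi^bE_{jl}\qquad(0\leq b<e\text{ if }j\leq l,\quad1\leq b\leq e\text{ if }j>l)
\end{equation}
form a $w$-orthogonal $\Z_p$-basis of $\mathfrak A$, with $w$-values $b/e+(l-j)/(ne)$. For the pairing ${\rm Tr}_{K/\Q_p}{\rm tr}(XY)$, the dual of $\mathfrak J^m$ is $\mathfrak J^{m_0-m}$ for a constant $m_0$, and the dual of $p^2\mathfrak J$ is $\gamma\mathfrak A$ for some $\gamma\in K^\times$. Let $(\fx_i)$ be the basis of $p^2\mathfrak J$ dual to $\gamma$ times (\ref{basis}). It is $w$-orthogonal, and $w(\fx_i)\in(2,3]$ is a constant minus the $w$-value of the corresponding element of (\ref{basis}).

Define a $p$-valuation on $H$ by
\[
\omega(g):=w(g-1)-2+\frac1{p-1}-\frac1{2ne}.
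\]
The $g_i:=\exp\fx_i$ form an ordered basis. With $\omega_i:=\omega(g_i)$, we have
\begin{equation}\label{range}
\frac1{p-1}<\omega_i<\frac p{p-1},\qquad\omega([g_i,g_j])>\omega_i+\omega_j.
\end{equation}
Put $b_i:=g_i-1$. For $m\geq1$, let $\cD_m$ be the completion of $\cD(H)$ for the valuation
\[
\textstyle\sum_\beta c_\beta b^\beta\longmapsto\min_\beta\big(v(c_\beta)+p^{-m}\sum_i\beta_i\omega_i\big).
\]
Here $g-1$ has valuation $\geq p^{-m}\omega(g)$. So by (\ref{range}) the symbols $X_i$ of the $b_i$ commute, and $\gr\cD_m=k_E[\eta^{\pm1}][X_i]$, where $\eta$ is the symbol of a uniformizer $\varpi_E$ of $E$. By \cite[\S~4]{ST}, the $\cD_m$ form a Fr\'echet-Stein presentation of $\cD(H)$. (The hypothesis (HYP) of \emph{loc.\ cit.} serves only to obtain this commutativity; see also \cite[\S~2.2]{PDi}.)

For a coadmissible $Q$, give $Q_m:=\cD_m\otimes_{\cD(H)}Q$ a good filtration. Let $\Ch_m(Q)$ be the image of the support of $\gr Q_m$ under the bijection $(\eta,X_i)\mapsto(\eta,X_i^{p^m})$ of $\overline k_E$-points. It can only shrink on passing to a subquotient. The grade of $Q_m$ is the codimension of $\Ch_m(Q)$, and the grading permutes the fibres over the $\eta$-line transitively. Hence for $m\gg0$, $\dim Q$ is the dimension of the fibre of $\Ch_m(Q)$ at $\eta=1$.

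The next two lemmas are versions of results in \cite{Sor}.

\begin{lemma}\label{product}
Let $M$ be a finitely generated $p$-torsion free $\co_E[[H]]$-module. For $m\gg0$, the set $\Ch_m(\cD(H)\otimes M)$ is the product of $\mathbb G_m$, with coordinate $\eta$, and a subset of affine space.
\end{lemma}

\begin{proof}
Filter $k_E[[H]]$ by giving $b_i$ the weight $\omega_i$. Choose a filtered free presentation $\overline F_2\ra\overline F_1\ra\overline F_0\ra M/\varpi_E\ra0$ which stays exact on graded modules. As $M$ is torsion free, it lifts to an exact sequence $F_2\ra F_1\ra F_0\ra M\ra0$. Filter $\cD_m\otimes F_\bullet$ using the degrees of the basis vectors of $\overline F_\bullet$, divided by $p^m$. For $m\gg0$, the differences of these degrees are smaller than $v(\varpi_E)$. The differentials are then filtered, and the graded complex is $(\gr\overline F_\bullet)[\eta^{\pm1}]$. It is exact in the middle, so the last differential is strict. Thus $\gr(\cD_m\otimes M)=\gr(M/\varpi_E)[\eta^{\pm1}]$.
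\end{proof}

Give ${\rm Sym}(\ug)=E[\fx_i]$ the Gauss valuation for which $\fx_i$ has weight $\omega_i$. We view the initial form ${\rm in}(F)\in k_E[\eta^{\pm1}][\fx_i]$ of a polynomial $F$ as a function on the space containing $\Ch_m(Q)$.

\begin{lemma}\label{symbol}
Let $F\in{\rm Sym}(\ug)$ be a homogeneous polynomial vanishing on the associated variety of $\Ann_{{\rm U}(\ug)}Q$. Then ${\rm in}(F)$ vanishes on $\Ch_m(Q)$ for $m\gg0$.
\end{lemma}

\begin{proof}
Replacing $F$ by a power, we may assume it is the leading part of some $u\in\Ann Q$, of order $a$. By (\ref{range}), the term of $\fx_i=\log(1+b_i)$ of smallest valuation in $\cD_m$ is the one of degree $p^m$. So $p^m\fx_i$ has valuation $\omega_i$ and symbol $X_i^{p^m}$. Write $p^{am}u$ as an ordered polynomial in the $p^m\fx_i$. The terms of order $<a$ have valuation tending to infinity with $m$. For $m\gg0$ the symbol of $p^{am}u$ is therefore ${\rm in}(F)(X_i^{p^m})$, and it kills $\gr Q_m$.
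\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
View ${\rm Sym}(\ug)$ as the ring of functions on $\ug^*=\prod_\sigma M_n(E)$, with generic point $(\xi_\sigma)$. By the choice of the $\fx_i$,
\[
\xi_\sigma=\sigma(\gamma)\,Z_\tau(\sigma\varpi),\qquad\tau:=\sigma|_{K_0},
\]
where $Z_\tau(t)=\sum Z_{\tau,b,j,l}\,t^bE_{jl}$ has the shape considered in \S~\ref{S21}. For fixed $(b,j,l)$, the linear forms $Z_{\tau,b,j,l}$ are obtained from the corresponding $\fx_i$ by the matrix $(\tau\zeta_a)$, which is invertible over $\co_E$. They are thus orthogonal coordinates, of weight a constant minus $b/e+(l-j)/(ne)$. If $t$ is given the weight $1/e$, every entry of every power of $Z_\tau(t)$ is homogeneous for these weights.

Let $t_\sigma$ be the symbol of $\sigma\varpi$. It is a non-zero multiple of a positive power of $\eta$. Since $\cZ$ acts through a finite dimensional quotient, the associated variety of the annihilator of $(\Pi^{\rm an})^*$ is nilpotent. Lemma \ref{symbol}, applied to the entries of $\xi_\sigma^n$, gives $Z_\tau(t_\sigma)^n=0$ on $\Ch_m((\Pi^{\rm an})^*)$. By Lemma \ref{product} we can vary $\eta$ while keeping $Z_\tau$ fixed. Hence $Z_\tau(t)^n=0$ identically in $t$ on this set, and so on $\Ch_m(Q)$.

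Let $I_\tau$ be the set of $\sigma\in I$ above $\tau$. For $\sigma\in I_\tau$, the entries of $Z_\tau(\sigma\varpi)^{n-1}$ vanish on the associated variety of $\Ann Q$. By Lagrange interpolation, so do the coefficients of the remainder of $Z_\tau(t)^{n-1}$ modulo $\prod_{\sigma\in I_\tau}(t-\sigma\varpi)$. By homogeneity, each coefficient of the remainder modulo $f_\tau:=\prod_{\sigma\in I_\tau}(t-t_\sigma)$ is either zero or the initial form of one of these. By Lemma \ref{symbol}, $f_\tau$ divides $Z_\tau^{n-1}$ on $\Ch_m(Q)$. Setting $\eta=1$ and applying Proposition \ref{nilp} to each $\tau$, we get
\[
\dim Q\leq\sum_\tau\big(en(n-1)/2-\#I_\tau\big)=d-\#I.\qedhere
\]
\end{proof}

\section{Wall-crossings of $\pi(D)$}

In this section we prove Theorem \ref{A}. We work with the dual $N:=\pi(D)^*$.

\subsection{Preliminaries}\label{S31}

Let $\chi$ be the infinitesimal character of $N$, $\fm_\chi\subset\cZ$ its kernel, and $U_\chi:={\rm U}(\ug)/\fm_\chi=\bigotimes_\sigma U_{\chi,\sigma}$. Let $T$ be the translation from $\chi$ to the most singular character, $T'$ the translation back, and $\Theta:=T'T$, with its adjunction maps $\iota:{\rm id}\ra\Theta$ and $\kappa:\Theta\ra{\rm id}$. By adjunction, $T$ kills $\Ker\iota$ and $\Coker\kappa$. Put $N^\sharp:=(\Theta N)[\fm_\chi]$. By \cite[Rem.~4.2 (1)]{Di}:
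\begin{itemize}
\item $\kappa_D$ is dual to $\iota:N\ra N^\sharp$;
\item $\iota_D$ is an isomorphism if and only if $\kappa:\Theta N\ra N$ is surjective.
\end{itemize}
Tensoring with an algebraic representation preserves the dimension and the Cohen-Macaulay property (\cite[Cor.~3.8]{Di}).

Suppose that $\mathbf h$ is strictly dominant. We index the simple roots by pairs $\alpha=(\sigma,i)$, the $\alpha$-wall being the one on which $h_{i,\sigma}$ and $h_{i+1,\sigma}$ meet. Let $T_\alpha$ be the translation to this wall, and $\Theta_\alpha$, $\iota_\alpha$, $\kappa_\alpha$ the corresponding wall-crossing and its maps. The functor $T$ factors through $T_\alpha$. For dominant $\mu$, let $M(\mu)$ be the Verma module of lowest weight $-\mu$, whose simple quotient is $L(\mu)^\vee$. Let $M_\alpha(\mu):=M(\mu)/M(s_\alpha\cdot\mu)$ be the parabolic Verma module.

We use the following results of \cite[\S~3--5]{BG}. Natural transformations between direct summands of the functors $-\otimes V$ on $U_\chi$-modules correspond bijectively to maps between their values on the dominant Verma module. The functor $-\otimes_{U_\chi}M(\lambda)$ is exact and faithful on Harish-Chandra bimodules, and identifies the ideals of $U_\chi$ with the submodules of $M(\lambda)$.

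The module $\Theta_\alpha M(\lambda)$ is a non-split extension of $M(s_\alpha\cdot\lambda)$ by $M(\lambda)$, and the radical of its endomorphism ring is spanned by $\iota_\alpha\kappa_\alpha$ (see \cite[Ch.~7]{Hum}). So for every $U_\chi$-module $X$ we have a complex
\[
C_\alpha(X):=\big[X\xrightarrow{\iota_\alpha}\Theta_\alpha X\xrightarrow{\kappa_\alpha}X\big]
\]
in homological degrees $2,1,0$, and $\Ker\kappa_\alpha$ is killed by $\fm_\chi$. Moreover, $C_\alpha(U_\chi)$ is a resolution of $U_\chi/J_\alpha$ by flat right modules, where $J_\alpha:=\Ann M_\alpha(\lambda)$. The homology of $C_\alpha(X)$ is therefore
\begin{equation}\label{tor}
H_i^\alpha(X)=\Tor_i^{U_\chi}(U_\chi/J_\alpha,X).
\end{equation}
A $U_\chi$-module is killed by $J_\alpha$ if and only if it is killed by $T_\alpha$.

\begin{lemma}\label{primes}
Let $Q\neq0$ be a $U_\chi$-module with $TQ=0$. There are non-zero primes $\fp,\fp'$ of $U_\chi$ with $Q[\fp]\neq0$ and $Q/\fp'Q\neq0$. Every non-zero prime contains a non-zero ideal of some $U_{\chi,\sigma}$. If $\mathbf h$ is strictly dominant, it contains some $J_\alpha$.
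\end{lemma}

\begin{proof}
The functor $T$ is exact, commutes with products, and does not kill $U_\chi$. So $U_\chi$ does not embed in a power of $Q$, that is, $\Ann Q\neq0$. Hence $Q$ is killed by a finite product of non-zero primes, which gives the first claim. By Duflo's theorem, each prime is the annihilator of a simple subquotient $L=\bigotimes L_\sigma$ of a Verma module, which gives the second. If the prime is non-zero, $L$ is not the simple Verma module, so some $T_\alpha$ kills it (\cite[Thm.~7.9]{Hum}).
\end{proof}

Ideals of $U_\chi$ are finitely generated and stable under the adjoint action. So for coadmissible $Q$, the modules $Q[\fp]$ and $Q/\fp'Q$ are coadmissible and inherit the group action.

\subsection{Flatness and surjectivity}\label{S32}

Let $M_\infty$ be the patched module of \cite{CEG1}, over $S_\infty\ra R_\infty$. Let $\fm\subset R_\infty[1/p]$ be the maximal ideal defining $\pi(D)$, with residue field $E$. Thus $N=\cD(H)\otimes_{E[[H]]}M_\infty[1/p]/\fm$, where $E[[H]]:=\co_E[[H]][1/p]$. Let $R$ be the $\fm$-adic completion of $R_\infty[1/p]$. We use the following facts.

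\begin{itemize}
\item[(P1)] $S_\infty$ is a power series ring over $\co_E$, say in $q$ variables, and $M_\infty$ is finitely generated projective over $S_\infty[[H]]$ (\cite[\S~2]{CEG1}). If $\Hom_{\Gal_K}(\rho,\rho(1))=0$, then $R$ is regular of dimension $q+c$. Indeed $H^2(\Gal_K,\ad\rho)=0$, and the other local factors of $R_\infty$ have regular generic fibre.
\item[(P2)] The functions on $({\rm Spf}\,R_\infty)^{\rm rig}$ act on $M_\infty^{\rm an}:=\cD(\Z_p^q\times H)\otimes_{S_\infty[[H]]}M_\infty$ (\cite[\S~3.1]{BHS1}). The centre $\cZ$ acts through the coefficients of the universal Sen polynomial (\cite{DPS1}).
\item[(P3)] For $\mu$ dominant and $H'\subset H$ open, the local deformation ring acts on $\Hom_{H'}(M_\infty,L(\mu)^\vee)$ through a reduced $p$-torsion free quotient whose points are de Rham of weights $\mu+\theta_K$. This is classical local-global compatibility, passed through the patching as in \cite[Lem.~4.17]{CEG1}, with the potentially semi-stable deformation rings of \cite{Ki}.
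\end{itemize}

The following is a form of miracle flatness (cf.\ \cite[App.~A]{GN}).

\begin{lemma}\label{miracle}
Let $A$ be an Auslander regular $E$-algebra, and $Q$ a finitely generated module over $B=A[[x_1,\dots,x_m]]$. Put $Q^0:=Q/(x_1,\dots,x_m)$. The following are equivalent:

(a) $\EE^i_B(Q)=0$ for $i>j$, and $j_A(Q^0)\geq j$;

(b) $Q$ is flat over $E[[x_1,\dots,x_m]]$, and $Q^0$ is Cohen-Macaulay of grade $j$ over $A$.
\end{lemma}

\begin{proof}
Write $B=B'[[x]]$. For a $B'$-module $Y$ we have $\EE_B^{i+1}(Y)=\EE^i_{B'}(Y)$. So if $x$ is injective on $Q$, there is an exact sequence
\begin{equation}\label{les}
\EE^i_B(Q)\xrightarrow{x}\EE^i_B(Q)\lra\EE^i_{B'}(Q/x)\lra\EE_B^{i+1}(Q).
\end{equation}
With Nakayama's lemma and induction on $m$, this gives (b) $\Rightarrow$ (a).

In general, let $Q_t$ be the $x$-power torsion of $Q$. It is a finite extension of quotients of $Q_t/x\subset Q/x$, so $j_B(Q_t)\geq j_{B'}(Q/x)+1$. By (\ref{les}), $j_B(Q/Q_t)\geq j_{B'}(Q/x)$. Hence $j_B(Q)\geq j_{B'}(Q/x)$, and by iteration $j_{B'}(Q/x)\geq j_A(Q^0)$.

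Assume (a). Then $Q$ is Cohen-Macaulay of grade $j$, hence pure, while $j_B(Q_t)>j$. So $Q_t=0$, and $Q/x$ satisfies (a) by (\ref{les}). By induction the $x_i$ form a regular sequence on $Q$ and $Q^0$ is Cohen-Macaulay of grade $j$. As $Q$ is complete, it is isomorphic to $Q^0[[x_1,\dots,x_m]]$ over $E[[x_1,\dots,x_m]]$, hence flat.
\end{proof}

From now on, $\cD_r$ denotes the usual Banach completion of $\cD(H)$ for the uniform group $H$, with $r=p^{-1/p^a}$ and $a\gg0$. We write $N_r:=\cD_r\otimes N$. Tensoring with an algebraic representation preserves finitely generated $\cD_r$-modules and commutes with $N\mapsto N_r$. The algebra $\cD_r$ is finite free over the closure of ${\rm U}(\ug)$, which is the $p$-adically completed enveloping algebra of a Lie lattice with $p$ inverted (\cite[\S~10]{AW}). In particular $\cD_r$ is flat over ${\rm U}(\ug)$.

Let $A$ be $\cD_r$ or $E[[H]]$. Let $s_1,\dots,s_q$ generate the preimage of $\fm$ in $S_\infty[1/p]$, and put
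\[
P:=\varprojlim_kA\otimes_{E[[H]]}M_\infty[1/p]/(s)^k,\qquad\cM:=\varprojlim_kA\otimes_{E[[H]]}M_\infty[1/p]/\fm^k.
\]
Then $P$ is finitely generated projective over $A[[s]]$, and $\cM$ is its $\fm$-adic completion.

\begin{proposition}\label{flat}
If $\Hom_{\Gal_K}(\rho,\rho(1))=0$, then $\cM$ is flat over $R$, and $N$ is Cohen-Macaulay of dimension $d$.
\end{proposition}

\begin{proof}
Let $y_1,\dots,y_l$ generate $\fm$. They make $P$ a module over the polynomial ring $A[[s]][y]$, with a projective Koszul resolution of length $l$. After completion, $\cM$ has projective dimension $\leq l$ over $A[[s,y]]$. By (P1), the kernel of $E[[s,y]]\twoheadrightarrow R$ is generated by $l-c$ members of a regular system of parameters. Hence $\EE^i_{A\widehat\otimes R}(\cM)=0$ for $i>c$. By Theorem \ref{C} with $I=\emptyset$, $j_A(\cM/\fm)\geq c$. For $A=E[[H]]$ this uses that $\cD(H)$ is faithfully flat over $A$. Now apply Lemma \ref{miracle}.
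\end{proof}

\begin{theorem}\label{surj}
Suppose $\Hom_{\Gal_K}(\rho,\rho(1))=0$, and let $V$ be an algebraic representation. No non-zero coadmissible submodule of $N\otimes V$ with infinitesimal character $\chi$ is killed by $T$. In particular $\iota:N\ra\Theta N$ is injective, and $\kappa_D$ is surjective.
\end{theorem}

\begin{proof}
Otherwise Lemma \ref{primes} gives a submodule $Q\neq0$ killed by a non-zero ideal of some $U_{\chi,\sigma}$. The ring $\gr U_{\chi,\sigma}$ is the coordinate ring of the nilpotent cone, a domain. So the associated variety of this ideal is a proper closed invariant subset of the cone, and it misses the regular orbit. By Kostant's theorem, $\cZ$ acts on $N\otimes V$ through a finite dimensional quotient. Theorem \ref{C} gives $\dim Q\leq d-1$. But $N\otimes V$ is pure of dimension $d$ by Proposition \ref{flat}.
\end{proof}

\subsection{Fontaine's operator}

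Assume from now on that $\mathbf h$ is strictly dominant, and take $A=\cD_r$. Put $\oR:=R/\fm_\chi R$ and $\oM:=\cM/\fm_\chi\cM=\cM\otimes_R\oR$.

By \cite{Fo} and \cite[\S~3.1--3.2]{BHS2}, the $B_{\rm dR}^+$-representation attached to an Artinian deformation of $\rho$ is equivalent to the data, for each $\sigma$, of a free module $D_{{\rm pdR},\sigma}$ of rank $n$, with a full flag and a nilpotent operator preserving it. Choosing bases and passing to the limit, we get triangular matrices $\nu_\sigma\in\mathfrak b(R)$. Up to sign, their diagonal entries are the differences between the universal Sen weights and $\mathbf h$. By (P2) they generate $\fm_\chi R$.

For $\alpha=(\sigma,i)$, let $u_\alpha\in\oR$ be the entry of $\nu_\sigma$ which links the weights $h_{i,\sigma}$ and $h_{i+1,\sigma}$. It is well defined up to a unit. Since $D_{\rm dR}(\rho)_\sigma$ is the kernel of $\nu_\sigma$ modulo $\fm$, condition (i) says that all the $u_\alpha$ are units.

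\begin{lemma}\label{smooth}
Suppose $D$ is generic. The diagonal entries of the $\nu_\sigma$ are part of a regular system of parameters of $R$. The $u_\alpha$ which are not units are part of a regular system of parameters of $\oR$.
\end{lemma}

\begin{proof}
By duality \cite{Liu}, $H^2_{(\varphi,\Gamma)}(t^m\ad D)$ is dual to a subspace of $\Hom_{(\varphi,\Gamma)}(D[\frac1t],D(1)[\frac1t])=0$. So $H^1(\ad D)\ra H^1(\ad D/t^m)$ is surjective. For $m\gg0$ the target is
\[
H^1(\Gal_K,\ad\rho\otimes B_{\rm dR}^+)=\bigoplus_\sigma\mathfrak b/[\nu_\sigma\bmod\fm,\mathfrak b].
\]
The tangent space of $R$ therefore surjects onto this space. The differentials of the functions in the lemma are pulled back from distinct matrix coordinates on $\bigoplus_\sigma\mathfrak b$ which vanish on the commutators. So they are linearly independent.
\end{proof}

\begin{proposition}\label{kills}
The element $u_\alpha$ kills $\oM/J_\alpha\oM$.
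\end{proposition}

\begin{proof}
Put $k:=h_{i,\sigma}-h_{i+1,\sigma}$. Let $\mathfrak X$ be the generic fibre of the local deformation ring. Over an affinoid of $\mathfrak X$, the $\sigma$-component of $D_{\rm dif}^+/t^{k+1}$ of the universal representation is a finite projective module over a finite cyclotomic extension of the coefficient ring. It carries a linear operator $\nabla$, and its formation commutes with base change (\cite{BC}, \cite{Bel}). Let $Y$ be a variable. The first Fitting ideal of $\Coker(\nabla-Y)$ cuts out the locus where $\nabla-Y$ has corank $\geq2$. It is $\Gamma$-stable, so it descends and glues. Let $\mathcal I$ be its image in $\co_{\mathfrak X}[Y]/(P_{{\rm Sen},\sigma}(Y))$. As $\mathfrak X$ is quasi-Stein, $\mathcal I$ is generated by its global sections. We represent these by polynomials $\phi(Y)\in\co(\mathfrak X)[Y]$.

The eigenvalues of $\nabla$ are the Sen weights plus $0,1,\dots,k$. Over an Artinian quotient of $\oR$, the generalized eigenspace for $h_{i,\sigma}$ thus has rank two. It is the subquotient of $D_{{\rm pdR},\sigma}$ of weights $h_{i,\sigma},h_{i+1,\sigma}$, and $\nabla-h_{i,\sigma}$ acts on it by $\pm\nu_\sigma$. Hence the elements $\phi(h_{i,\sigma})$ generate the ideal $u_\alpha\oR$.

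Let $\Omega$ be the set of dominant $\mu$ with $\langle\mu-\lambda,\alpha^\vee\rangle=0$, and put $\phi_\mu:=\phi(\mu_{i,\sigma}+n-i)$. At a de Rham point $\nabla$ is semisimple. So for $\mu\in\Omega$, the function $\phi_\mu$ vanishes at all de Rham points of weights $\mu+\theta_K$.

Write $M_\infty^{\rm an}$ as a direct summand of a free module. Extended by zero, the endomorphism $\phi_\mu$ is given by a matrix $\Phi(\mu)$ over $\cD(\Z_p^q)\widehat\otimes\cD(H)$, polynomial in $\mu$. By (P3), for $\mu\in\Omega$ and $H'$ open normal in $H$, its entries map to zero in $\cD(\Z_p^q)\otimes\End(L(\mu)^\vee\otimes E[H/H'])$. Expand them as power series in $s$, and apply Proposition \ref{density} to each coefficient. We find that $\Phi(\lambda)$ has entries in $\widetilde J_\alpha\cD_r[[s]]$, where $\widetilde J_\alpha\subset{\rm U}(\ug)$ is the preimage of $J_\alpha$. Thus $\phi_\lambda P\subset\widetilde J_\alpha P$. As $\phi_\lambda=\phi(h_{i,\sigma})$, the proposition follows by completion.
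\end{proof}

\subsection{The conditions (i), (ii) and (iii)}

In this subsection we assume $\Hom_{\Gal_K}(\rho,\rho(1))=0$.

\begin{lemma}\label{walls}
Condition (iii) holds if and only if $H_0^\alpha(N)=0$ for all $\alpha$. Condition (ii) holds if and only if $H_1^\alpha(N)=0$ for all $\alpha$.
\end{lemma}

\begin{proof}
The module $\Coker\kappa$ is the largest quotient of $N$ killed by $T$. So the first claim follows from Lemma \ref{primes}.

For the second, we first show that $T(N^\sharp/N)=0$. The module $TN$ has an infinitesimal character (\cite[Prop.~3.1]{Di}). The functor $T'$ sends the most singular Verma module to the antidominant projective, whose endomorphism ring is the coinvariant algebra $C$, a quotient of $\cZ$ (\cite{Soe}). By \cite{BG} it follows that $T\Theta N\cong TN\otimes_EC$, with the action of $\cZ$ on $\Theta N$ inducing its action on $C$. Moreover $T\iota$ is given by a non-zero element of the socle of $C$. This socle is a line, so $TN^\sharp=TN$.

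Suppose $N^\sharp\neq N$. By Lemma \ref{primes} there are $\alpha$ and $N\subsetneq N'\subset N^\sharp$ with $T_\alpha(N'/N)=0$. By Theorem \ref{surj}, $\iota_\alpha:N'\ra\Theta_\alpha N'=\Theta_\alpha N$ is injective. It lands in $\Ker\kappa_\alpha$, so $N'/N$ embeds in $H_1^\alpha(N)$.

Conversely, put $N'':=\Ker(\kappa_\alpha:\Theta_\alpha N\ra N)$. This is a $U_\chi$-module, and $T$ kills $N''/N=H^\alpha_1(N)$. By Theorem \ref{surj}, $\iota:N''\ra\Theta N''=\Theta N$ is injective. So $H_1^\alpha(N)$ embeds in $N^\sharp/N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} (1), (2)]
By Proposition \ref{flat} and Theorem \ref{surj}, only the implications remain.

The module $P$ is flat over ${\rm U}(\ug)$, so $P/\fm_\chi$ is flat over $U_\chi$. By (\ref{tor}), $C_\alpha(P/\fm_\chi)$ has homology only in degree $0$. Its terms are finitely generated over the noetherian ring $\cD_r[[s]][y]$, so this persists after $\fm$-adic completion. Thus $C_\alpha(\oM)$ is a resolution of $Q_\alpha:=\oM/J_\alpha\oM$. Its terms are flat over $\oR$ by Proposition \ref{flat}. Hence
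\begin{equation}\label{fibre}
H_i^\alpha(N_r)=\Tor_i^{\oR}(Q_\alpha,E).
\end{equation}

If (i) holds, every $Q_\alpha$ is zero by Proposition \ref{kills}, which gives (iii). If (iii) holds, every $Q_\alpha$ is zero by Nakayama's lemma, and (\ref{fibre}) gives (ii).

Finally let $D$ be generic. If $u_\alpha$ is a unit, then $Q_\alpha=0$. Otherwise $u_\alpha$ is a regular parameter of $\oR$ which kills $Q_\alpha$. The Koszul complex then shows that $Q_\alpha\otimes_{\oR}E$ is a direct summand of $\Tor_1^{\oR}(Q_\alpha,E)$. So (ii) implies (iii).
\end{proof}

\subsection{A counterexample}

\begin{proof}[Proof of Theorem \ref{A} (3)]
The representation $\rho$ is not de Rham, since $H^1_g(\Gal_{\Q_p},E(-1))=0$. So (i) holds. As $p\geq5$, $\rho$ has a lattice with non-split reduction $\overline\rho$, and we use this lattice. Let $\Pi$ be the patched Banach representation. We twist so that its central character is trivial.

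Let $\varepsilon$ be the cyclotomic character. Let $\Pi_1$ be the continuous induction of $\varepsilon\otimes\varepsilon^{-1}$ from the upper triangular Borel subgroup, $\overline\Pi_1$ its reduction, and $\widehat{\rm St}$ the continuous Steinberg representation. Let $\mathfrak C$ be the category dual to that of locally admissible $\co_E$-torsion representations of ${\rm PGL}_2(\Q_p)$. We compute $\Ext$-groups of Banach representations in $\mathfrak C$, on dual lattices, and invert $p$.

By \cite[\S~4, \S~6]{CEG2}, which covers this $\overline\rho$, we have $\Pi^*=(\widetilde P/\mathfrak a\widetilde P)[1/p]$. Here $\widetilde P$ is the projective envelope of $\overline\Pi_1^\vee$ in $\mathfrak C$, its endomorphism ring is the deformation ring of $\overline\rho$ with fixed determinant, and $\mathfrak a$ is the ideal of $\rho$. By \cite[\S~10]{Pa}, $\Pi$ has finite length, its constituents are among $1$, $\widehat{\rm St}$ and $\Pi_1$, and Colmez's functor sends it to $\rho$. So the last two constituents occur exactly once.

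There is no non-zero map from $\widetilde P$ to the duals of $1$ and $\widehat{\rm St}$. Hence $\Pi$ has socle $\Pi_1$. As $\mathfrak a\widetilde P$ is a quotient of a finite sum of copies of $\widetilde P$, we also get $\Ext^1(1,\Pi)=0$.

Next, $\Ext^i(1,\overline\Pi_1)=0$ for all $i$. Indeed, these groups may be computed among smooth representations (\cite[\S~5]{Pa}). By Shapiro's lemma they are cohomology groups of the Borel subgroup. Its unipotent radical $\Q_p$ has no higher mod $p$ cohomology, and the torus acts by a non-trivial character. Therefore $\Ext^i(1,\Pi_1)=0$ for all $i$, and so
\[
\Hom(1,\Pi/\Pi_1)=\Ext^1(1,\Pi/\Pi_1)=0.
\]
The first equality shows that $\Pi/\Pi_1$ has socle $\widehat{\rm St}$. Since $\Ext^1(1,\widehat{\rm St})\neq0$, the second shows that $\Pi/\Pi_1\neq\widehat{\rm St}$. Thus $\Pi$, and hence $\pi(D)$, has the trivial representation as a quotient. This quotient is killed by $T_\lambda^{-\theta_K}$, so $\kappa_D$ is not surjective.
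\end{proof}

The proof of \cite[Thm.~1.6 (1)]{Di} for $\GL_2(\Q_p)$ uses that $\pi(D)^*$ has no ${\rm U}(\ug)$-finite vectors. This fails for the patched representation at the above point, which should therefore be excluded there.

\section{Hodge filtration hypercubes}

Throughout this section $D$ is generic and $\mathbf h$ is strictly dominant. We first work with any $n$, and then prove Theorem \ref{B}.

\subsection{Exactness and dimensions}

For each $\sigma$, fix a simple root $\alpha$ of $\ug_\sigma$, and write $\sigma$ in place of $\alpha$ in all subscripts. Define $\vartheta_\sigma^\pm$ and $\nabla_\sigma^\pm$ by (\ref{functors}). Put $W_\sigma:=\nabla_\sigma^-\vartheta_\sigma^+$, and $X_I:=X/\sum_{\sigma\in I}J_\sigma X=\nabla_I^-X$.

Suppose $\iota_\sigma$ is injective on $X$. Since $T_\sigma$ kills $\nabla^+_\sigma X$, we have $\vartheta_\sigma^-\vartheta_\sigma^+X=\vartheta^-_\sigma X$. So there are exact sequences
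\begin{equation}\label{four}
\begin{aligned}
&0\ra X\ra\vartheta_\sigma^+X\ra\nabla_\sigma^+X\ra0,&\quad&0\ra\vartheta_\sigma^+X\ra\Theta_\sigma X\ra\vartheta_\sigma^-X\ra0,\\
&0\ra\vartheta_\sigma^-X\ra X\ra\nabla_\sigma^-X\ra0,&&0\ra\vartheta_\sigma^-X\ra\vartheta_\sigma^+X\ra W_\sigma X\ra0.
\end{aligned}
\end{equation}
In particular $W_\sigma X$ is an extension of $\nabla_\sigma^+X$ by $\nabla_\sigma^-X$. We let $F_\sigma$ denote any of the five functors $\vartheta_\sigma^\pm$, $\nabla_\sigma^\pm$, $W_\sigma$. Its \emph{degree} is $0$ for $\vartheta^\pm_\sigma$, and $1$ for the others.

\begin{theorem}\label{cube}
(1) Let $F$ be a composite of functors $F_\tau$ for distinct embeddings $\tau$, of total degree $i$. Then $FN$ is canonically independent of the order of the factors, and is Cohen-Macaulay of dimension $d-i$. If $\sigma$ does not occur in $F$, then $\iota_\sigma$ is injective on $FN$, and $F$ carries the sequences (\ref{four}) for $N$ to those for $FN$.

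(2) There are $\GL_n(K)$-equivariant isomorphisms $\nabla_\sigma^+N\cong\nabla_\sigma^-N$ and $W_\sigma N\cong(\nabla_\sigma^-N)^{\oplus2}$.
\end{theorem}

We will realize each $FN_r$ as the fibre of a flat family. For $S\subset\Sigma_K$, let $R^S$ be the quotient of $\oR$ by those $u_\sigma$, $\sigma\notin S$, which are not units. For $I\subset S$, put $R_I^S:=R^S/(u_\sigma)_{\sigma\in I}$, which is regular or zero. For an $R^S$-module $X$, write $X^0:=X\otimes_{R^S}E$.

Let $X$ be a finitely generated $\cD_r\widehat\otimes R^S$-module with infinitesimal character $\chi$. We call $X$ \emph{$S$-good of grade $j$} if for every $I\subset S$:
\begin{itemize}
\item[(a)] $H_1^\sigma(X_I)=H_2^\sigma(X_I)=0$ for $\sigma\in S\setminus I$;
\item[(b)] $X_I$ is a flat $R^S_I$-module, and $X_I^0$ is Cohen-Macaulay of grade $j+\#I$.
\end{itemize}

\begin{lemma}\label{start}
The module $\oM$ is $\Sigma_K$-good of grade $c$.
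\end{lemma}

\begin{proof}
Since $P/\fm_\chi$ is flat over $\bigotimes_\sigma U_{\chi,\sigma}$, it satisfies (a). So does its completion $\oM$. By (a), $\oM_I$ has a resolution of length $2\#I$ by direct summands of modules $\oM\otimes V$. These are flat over $\oR$, with Cohen-Macaulay fibre of grade $c$. By Lemma \ref{miracle}, $\EE^i(\oM_I)=0$ over $\cD_r\widehat\otimes\oR$ for $i>c+2\#I$.

By Proposition \ref{kills}, $\oM_I$ is a module over $R':=R_I^{\Sigma_K}$, which we may assume non-zero. By Lemma \ref{smooth}, $\EE^i(\oM_I)=0$ over $\cD_r\widehat\otimes R'$ for $i>c+\#I$. The fibre $(N_r)_I$ has grade $\geq c+\#I$ by Theorem \ref{C}. Lemma \ref{miracle} now gives (b).
\end{proof}

\begin{lemma}\label{step}
Let $\sigma\in S$.

(1) If $X$ is $S$-good, then $\iota_\sigma$ is injective on $X^0$. If $0\ra X\ra Y\ra Z\ra0$ is an exact sequence of $S$-good modules, then $0\ra F_\sigma X^0\ra F_\sigma Y^0\ra F_\sigma Z^0\ra0$ is exact.

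(2) Let $X$ be $S$-good of grade $j$. Put $S':=S\setminus\{\sigma\}$ and $X':=X\otimes_{R^S}R^{S'}$. Then $X'$ and $\Theta_\sigma X'$ are $S'$-good of grade $j$, and $F_\sigma X'$ is $S'$-good of grade $j+\deg F_\sigma$. The sequences (\ref{four}) for $X'$ are exact, and their fibres are those for $X^0$.
\end{lemma}

\begin{proof}
If $u_\sigma$ is a unit, then $C_\sigma(X)$ is an exact complex of flat modules and both claims are clear. Assume it is not.

(1) As in (\ref{fibre}), $H_i^\sigma(X^0)=\Tor_i^{R^S}(X_\sigma,E)$. Since $X_\sigma$ is flat over $R^S/u_\sigma$, this is zero for $i=2$, and is functorially isomorphic to $X_\sigma^0$ for $i=0,1$. By (a), the sequence $0\ra X_\sigma\ra Y_\sigma\ra Z_\sigma\ra0$ is exact, and by flatness so is its fibre. This proves the claim for $\nabla_\sigma^\pm$. The other cases follow from (\ref{four}).

(2) For $I\subset S'$, the element $u_\sigma$ is injective on $X_I$. So $X'$ is $S'$-good of grade $j$. The same holds for $\Theta_\sigma X'$, because $\Theta_\sigma$ commutes with the functors at the other embeddings. By definition $X_\sigma$ is $S'$-good of grade $j+1$. We have $H_i^\sigma(X')=\Tor_i^{R^S}(X_\sigma,R^S/u_\sigma)$. Hence $\iota_\sigma$ is injective on $X'$, and $\nabla_\sigma^\pm X'\cong X_\sigma$.

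Let $0\ra Y_1\ra Y_2\ra Y_3\ra0$ be exact, with $Y_3$ $S'$-good. By (a), it stays exact under $(-)_I$ for $I\subset S'$. Suppose $Y_2$ is $S'$-good of grade $j$, and $Y_3$ has grade $j$ or $j+1$. Then the long exact sequences for $H_i^\tau$, $\Tor$ and $\EE^i$ show that $Y_1$ is $S'$-good of grade $j$. We apply this first to $\vartheta_\sigma^-X'=\Ker(X'\ra X_\sigma)$, and then to $\vartheta_\sigma^+X'=\Ker(\Theta_\sigma X'\ra\vartheta_\sigma^-X')$.

The module $(W_\sigma X')_I$ is an $R_I^{S'}$-module, being a quotient of $(\vartheta_\sigma^+X')_I$. It is a self-extension of $X_{I\cup\{\sigma\}}$. So $W_\sigma X'$ is $S'$-good of grade $j+1$. Finally, all the terms of (\ref{four}) for $X'$ are flat, so these sequences stay exact on fibres.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cube}]
(1) The assertions can be checked after applying $\cD_r\otimes-$. By Lemmas \ref{start} and \ref{step} (2), $FN_r$ is the fibre of an $S$-good module of grade $c+i$, where $S$ is the set of embeddings not occurring in $F$. This gives the Cohen-Macaulay property and the injectivity of $\iota_\sigma$.

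Let $X$ be $S$-good, and $\sigma\neq\tau$ in $S$. By Lemma \ref{step}, $F_\tau$ preserves the exactness of the sequences (\ref{four}) for $X^0$. It also commutes with $\Theta_\sigma$, $\iota_\sigma$ and $\kappa_\sigma$. Hence it carries these sequences to those for $F_\tau X^0$. In particular $F_\tau F_\sigma X^0\cong F_\sigma F_\tau X^0$ canonically, and the rest of (1) follows.

(2) We may assume that $u_\sigma$ is not a unit. By Proposition \ref{flat}, each map $R\ra E[\epsilon]/\epsilon^2$ gives a $\GL_n(K)$-equivariant self-extension $\widetilde N$ of $N$.

First choose a map that factors through $\oR$ and sends $u_\sigma$ to $\epsilon$. We get a connecting homomorphism $H_1^\sigma(N)\ra H_0^\sigma(N)$. Under (\ref{fibre}) it becomes the connecting map $\Tor_1^{\oR}(\oM_\sigma,E)\ra\oM_\sigma^0$. This is bijective, because $\oM_\sigma$ is flat over $\oR/u_\sigma$. So $\nabla_\sigma^+N\cong\nabla_\sigma^-N$.

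It remains to split $W_\sigma N$. Write $T_\sigma$ as a direct summand of $-\otimes V$. On modules killed by $\fm_\chi^2$, the projector onto this summand is the action of some $z\in\cZ$, and $\kappa_\sigma\iota_\sigma$ is its partial trace over $V$. This partial trace is an element $z_\sigma\in\cZ$. As a function of the highest weight $\mu$,
\[
z_\sigma(\mu)=\sum_\nu z(\mu+\nu)\,\frac{\mathbf d(\mu+\nu)}{\mathbf d(\mu)},
\]
where $\nu$ runs over the weights of $V$ and $\mathbf d$ is Weyl's dimension polynomial. This is the formula of \cite{Ber}; one checks it by taking traces on $L(\mu)\otimes V$. Near the dominant weight with character $\chi$, only the extremal weight $\nu$ that leads to the wall contributes (\cite[Lem.~7.5]{Hum}). There $\mathbf d(\mu+\nu)$ has a simple zero. So $z_\sigma\in\fm_\chi\setminus\fm_\chi^2$.

By Lemma \ref{smooth} we can choose $\widetilde N$ on which $z_\sigma$ acts as $\epsilon$. Lift $x\in\vartheta_\sigma^+N$ to $\tilde x\in\Theta_\sigma\widetilde N$. Then $\kappa_\sigma(\tilde x)$ lies in $\epsilon\widetilde N\cong N$, and is well defined modulo $\vartheta_\sigma^-N$. This gives an equivariant map $\vartheta_\sigma^+N\ra\nabla_\sigma^-N$ whose composite with $\iota_\sigma$ is the projection $N\ra\nabla_\sigma^-N$. It induces a retraction of $W_\sigma N$ onto $\nabla_\sigma^-N$.
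\end{proof}

\subsection{The case of $\GL_2(K)$}

Let $n=2$. In \cite{Di}, $\vartheta_\sigma^+$ is defined as $\Theta_\sigma(-)[\fm_\chi]$, and $\nabla_I^+$ as the total cokernel of the cube $(\vartheta_{I'}^+)_{I'\subset I}$. The first agrees with our definition when $\iota_\sigma$ is injective (\cite[Lem.~A.3]{Di}). On the modules $\vartheta_J^+N$, the second agrees with ours by Theorem \ref{cube} (1), taking cokernels in one direction at a time.

\begin{proof}[Proof of Theorem \ref{B}]
(1) By Theorem \ref{cube} (1), only the duality remains. We first show that
\begin{equation}\label{selfdual}
\EE^c(N)\cong N\otimes_E\delta_D\circ\det,\qquad c=3d_K.
\end{equation}
Put $\Lambda:=S_\infty[[H]][1/p]$ and $M':=\Hom_\Lambda(M_\infty[1/p],\Lambda)$. In \cite[\S~D.2, D.3]{Di}, Ding, Hu and Wang identify $M'$ with a patched module. They show, for every $K$, that $M'/\fm$ is equivariantly isomorphic to the twist of $M_\infty[1/p]/\fm$ by $\delta_D\circ\det$.

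They deduce (\ref{selfdual}) when $M_\infty$ is flat over $R_\infty$, but flatness at $\fm$ is enough. Let $G_\bullet$ be a finite projective resolution of $E$ over $R_\infty[1/p]$. By Proposition \ref{flat} for $A=E[[H]]$, the complex $M_\infty\otimes G_\bullet$ is an equivariant $\Lambda$-projective resolution of $M_\infty[1/p]/\fm$. Therefore
\[
\EE^c_{E[[H]]}(M_\infty[1/p]/\fm)\cong\EE_\Lambda^{q+c}(M_\infty[1/p]/\fm)\cong M'\otimes\Ext^{q+c}_{R_\infty[1/p]}(E,R_\infty[1/p])\cong M'/\fm.
\]
Extending scalars to $\cD(H)$ gives (\ref{selfdual}).

Now let $X=FN$ have grade $j$, and suppose $\sigma$ does not occur in $F$. The functor $\EE^j$ commutes with $\Theta_\sigma$ and exchanges $\iota_\sigma$ with $\kappa_\sigma$ (\cite[Cor.~3.7, Lem.~4.25]{Di}). All the terms of (\ref{four}) are Cohen-Macaulay, so dualizing gives exact sequences
\begin{gather*}
0\ra\EE^j\vartheta_\sigma^+X\ra\EE^jX\ra\EE^{j+1}\nabla_\sigma^+X\ra0,\qquad0\ra\EE^j\vartheta_\sigma^-X\ra\Theta_\sigma\EE^jX\ra\EE^j\vartheta_\sigma^+X\ra0,\\
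0\ra\EE^jX\ra\EE^j\vartheta_\sigma^-X\ra\EE^{j+1}\nabla_\sigma^-X\ra0.
\end{gather*}
They show that $\EE^j\vartheta_\sigma^\pm X\cong\vartheta_\sigma^\mp\EE^jX$ and $\EE^{j+1}\nabla_\sigma^\pm X\cong\nabla_\sigma^\mp\EE^jX$. The duality follows from (\ref{selfdual}) by induction.

(2) Let $\sigma\in I$ and $I':=I\setminus\{\sigma\}$. By Theorem \ref{cube},
\[
\nabla_I^-\vartheta_I^+N=\nabla_{I'}^-W_\sigma\vartheta_{I'}^+N\cong\nabla_{I'}^-\vartheta_{I'}^+W_\sigma N.
\]
Repeating this gives $\nabla_I^-\vartheta_I^+N\cong(\prod_{\sigma\in I}W_\sigma)N$. Move each $W_\sigma$ in turn to the innermost place and apply Theorem \ref{cube} (2). The result is $(\nabla_I^-N)^{\oplus2^{\#I}}$. For the last claim, $\vartheta_{\Sigma_K}^+N=\pi(\Delta,\lambda)^*$, and $\nabla_{\Sigma_K}^-$ is dual to taking locally algebraic vectors (\cite[Prop.~4.13]{Di}).

(3) Put $Q:=\nabla_\sigma^-X$. Since $F_\sigma X=FF_\sigma N$ for $X=FN$, Theorem \ref{cube} gives $\nabla_\sigma^+X\cong Q$ and $W_\sigma X\cong Q^{\oplus2}$. Every map $\vartheta_\sigma^+X\ra Q$ factors through $W_\sigma X$. This gives the first isomorphism.

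For the second, we argue as in \cite[\S~4.2.4]{Di}. By adjunction $\Hom(Q,\Theta_\sigma X)=0$. So the connecting map $\Hom(Q,W_\sigma X)\ra\Ext^1(Q,\vartheta_\sigma^-X)$ is injective. Let $Y$ be an extension of $Q$ by $\vartheta_\sigma^-X$. It is killed by $\fm_\chi$, because $\Hom(Q,\vartheta_\sigma^-X)=0$. The map $\iota_\sigma:Y\ra\vartheta_\sigma^+Y=\vartheta_\sigma^+X$ exhibits $Y$ as a pull-back of the last sequence of (\ref{four}). So the connecting map is also surjective.
\end{proof}

\appendix
\section{Density of locally algebraic functions along a wall}

We prove the result used in Proposition \ref{kills}. It says that the ideal $\widetilde J_\alpha=\Ann_{{\rm U}(\ug)}M_\alpha(\lambda)$ is detected by locally algebraic functions. For related control theorems in affinoid enveloping algebras, see \cite{Sta}. Recall that $\Omega$ is the set of dominant $\mu$ with $\langle\mu-\lambda,\alpha^\vee\rangle=0$.

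\begin{proposition}\label{density}
Let $\delta(\mu)$ be a polynomial in $\mu$ with coefficients in $\cD(H)$. Suppose that $\delta(\mu)$ kills $L(\mu)^\vee\otimes E[H/H']$ for all $\mu\in\Omega$ and all open normal $H'\subset H$. Then $\delta(\lambda)\in\widetilde J_\alpha\cD_r$ for every $r$.
\end{proposition}

\begin{proof}
Put $\ug_0:=\bigoplus_\sigma\mathfrak{gl}_n(\co_E)$. For $m\geq0$, let $\widehat U_m$ be the $p$-adic completion of ${\rm U}(p^m\ug_0)$, with $p$ inverted. It is a noetherian Banach algebra, so its ideals are closed.

For $r'=p^{-1/p^a}$, the algebra $\cD_{r'}$ is free over the closure of ${\rm U}(\ug)$, with a basis of representatives $h$ of $H/H^{p^a}$ (\cite[\S~10]{AW}). Write $\delta(\mu)=\sum_hv_h(\mu)h$. Taking $H'=H^{p^a}$, we see that each $v_h(\mu)$ kills $L(\mu)^\vee$. For any given $m$, the closure of ${\rm U}(\ug)$ maps to $\widehat U_m$ once $a$ is large. Also $\widehat U_m$ maps to $\cD_r$ for $m$ large. So it suffices to find a constant $C$ with the following property: if $m\geq C$, and a polynomial $v(\mu)$ with coefficients in $\widehat U_m$ kills $L(\mu)^\vee$ for all $\mu\in\Omega$, then $v(\lambda)\in\widetilde J_\alpha\widehat U_{m-C}$.

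Let $e_\gamma$ be the projectors onto the isotypic components of the adjoint action on ${\rm U}(\ug)$. After a twist by $\det^j$, the lattice ${\rm U}_{\leq j}(\ug_0)$ is a polynomial representation of degree $nj$ of each factor $\GL_n$. By Schur-Weyl duality, the central idempotents of the Schur algebra of degree $nj$ are images of those of $\Q[S_{nj}]$, so their denominators divide $(nj)!$. Hence there is $C$ with
\[
e_\gamma{\rm U}_{\leq j}(\ug_0)\subset p^{-Cj}{\rm U}_{\leq j}(\ug_0)\qquad\text{for all }\gamma,j.
\]
Any $v\in\widehat U_m$ is a sum $\sum_jc_jp^{mj}v_j$ with $v_j\in{\rm U}_{\leq j}(\ug_0)$ and $c_j\ra0$. So $e_\gamma v$ converges in $\widehat U_{m-C}$, and $v=\sum_\gamma e_\gamma v$ there. The map to $\End L(\mu)^\vee$ is continuous and equivariant, so $e_\gamma v(\mu)$ kills $L(\mu)^\vee$. It remains to show that $e_\gamma v(\lambda)\in\widetilde J_\alpha\widehat U_{m-C}$.

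For $\mu\in\Omega$, the modules $M_\alpha(\mu)$ have a common basis of weight vectors, on which $\ug_0$ acts by matrices with entries in $\co_E[\mu]$. So $\widehat U_{m-C}$ acts on their completions, and each matrix coefficient of $e_\gamma v(\mu)$ is $p$-adically continuous in $\mu$. Choose an integral weight $\nu$ orthogonal to $\alpha^\vee$ and positive on the other simple coroots, and take $\mu=\lambda+p^b\nu$. For $b\gg0$, a given weight space of $M_\alpha(\mu)$ injects into $L(\mu)^\vee$, so a given matrix coefficient vanishes at $\mu$. Letting $b\ra\infty$, we see that $e_\gamma v(\lambda)$ kills $M_\alpha(\lambda)$.

By Kostant's theorem, $e_\gamma U_\chi$ is finite dimensional. Hence $e_\gamma v(\lambda)$ is congruent modulo $\fm_\chi\widehat U_{m-C}$ to an element of ${\rm U}(\ug)$. This element kills $M_\alpha(\lambda)$, so it lies in $\widetilde J_\alpha$. As $\fm_\chi\subset\widetilde J_\alpha$, the proposition follows.
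\end{proof}

\end{document}
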